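\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cc}{\mathsf c}
\newcommand{\mm}{\mathsf m}
\newcommand{\nn}{\mathsf n}
\newcommand{\sss}{\mathsf s}
\newcommand{\vv}{\mathsf v}
\newcommand{\ww}{\mathsf w}

\begin{document}
\title{Near optimal entropy of eigenfunctions on\\ Weil--Petersson random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, with probability tending to $1$ as $g\to\infty$, every semiclassical measure of a Weil--Petersson random closed hyperbolic surface of genus $g$ has entropy at least $1-(\log g)^{-1/9}$. The high energy limit is taken on the fixed surface, and no eigenfunction is excluded. The maximal value $1$ is attained only by Liouville measure, and the general lower bound of Anantharaman and Nonnenmacher is $\frac12$. Together with a uniform spectral gap, our theorem gives quantum unique ergodicity up to an error that tends to zero with the genus.

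The proof combines Bernstein's inequality, used in the spirit of the polynomial method, with an average over moduli space that reaches large multiples of the Ehrenfest time. Its main ingredient is an uncertainty principle for Eichler integrals on tangle-free surfaces.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Let $X$ be a closed connected hyperbolic surface and let $\psi_j$ be normalised Laplace eigenfunctions with eigenvalues $\lambda_j\to\infty$. Along a subsequence,
\[
\langle\Op_{h_j}(a)\psi_j,\psi_j\rangle\to\int_{SX}a\,d\mu,\qquad h_j=\lambda_j^{-1/2},\quad a\in C_c^\infty(T^*X),
\]
where $\mu$ is a probability measure on the unit (co)tangent bundle $SX$, invariant under the geodesic flow $\varphi_s$. Such limits are the \emph{semiclassical measures} of $X$. The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} asserts that Liouville measure $\mu_L$ is the only one. The Kolmogorov--Sinai entropy of an invariant measure satisfies $0\le h_{KS}(\mu)\le1$, and equals $1$ only for $\mu_L$. The conjecture therefore says that semiclassical measures have entropy $1$. Anantharaman and Nonnenmacher \cite{AN} proved that $h_{KS}(\mu)\ge\frac12$.

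We sample $X$ from the moduli space $\mathcal M_g$ according to the Weil--Petersson probability measure $\mathbb P_g$. Our main result is the following.

\begin{thm}\label{thm:main}
With probability tending to $1$ as $g\to\infty$, every semiclassical measure $\mu$ of a Weil--Petersson random surface $X\in\mathcal M_g$ satisfies
\[
h_{KS}(\mu)\ge1-(\log g)^{-1/9}.
\]
\end{thm}

Since entropy is affine, the closed geodesics together carry at most $(\log g)^{-1/9}$ of the mass of $\mu$. Adding a spectral gap gives equidistribution.

\begin{thm}\label{thm:que}
Let $\eta>0$. With probability tending to $1$ as $g\to\infty$,
\[
\Big|\int a\,d\mu-\int a\,d\mu_L\Big|\le\eta
\]
for every semiclassical measure $\mu$ of $X$ and every $1$-Lipschitz $a:SX\to[-1,1]$.
\end{thm}

Theorem \ref{thm:main} comes from an almost sure statement under an explicit geometric condition.

\begin{defn}
A closed surface $X=\Gamma\backslash\HH$ is \emph{$L$-admissible} if its systole is at least $1/L$, and any two distinct axes of elements of $\Gamma$ with translation length at most $40L$ are at distance at least $3L^2$.
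\end{defn}

For example, any surface with systole greater than $40L$ is $L$-admissible when $L\ge1$.

\begin{thm}\label{thm:ae}
There is an absolute constant $C$ such that the following holds for $0<c<\frac1{10}$ and $L\ge Cc^{-4}\log(1/c)$. In every genus, almost every $L$-admissible surface has the property that all its semiclassical measures have entropy at least $1-4c$.
\end{thm}

\begin{rem}
The exponent $\frac19$ has not been optimised. We do not prove the Rudnick--Sarnak conjecture for any individual surface.
\end{rem}

\subsubsection*{Motivation}

Anantharaman and Monk \cite{AM} showed that a typical surface of large genus has a nearly optimal spectral gap, and Hide, Macera and Thomas \cite{HMT} obtained the rate $\lambda_1\ge\frac14-O(g^{-b})$ for some $b>0$. The latter authors motivate the finer study of $\lambda_1$ by the conjecture of Bohigas, Giannoni and Schmit \cite{BGS} on chaotic spectra. Like quantum unique ergodicity, that conjecture was made about a \emph{fixed} surface at \emph{high} energy. Results on random surfaces have mostly taken the limits in the other order, fixing a spectral window while $g\to\infty$.

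It is natural to ask whether the randomness of the surface still helps when $\lambda\to\infty$ first. One then has only $6g-6$ parameters with which to control infinitely many eigenfunctions. Theorem \ref{thm:main} shows that these parameters suffice to close the gap between $\frac12$ and $1$ asymptotically. The remaining question is the following.

\begin{problem}
For fixed $g$, does quantum unique ergodicity hold for almost every $X\in\mathcal M_g$?
\end{problem}

\subsection{Related work}

\subsubsection*{Semiclassical measures}
By the theorem of Shnirelman, Zelditch and Colin de Verdi\`ere (see \cite[Chapter 15]{Zw}), a density one subsequence of any eigenbasis equidistributes. Lindenstrauss \cite{Li} proved quantum unique ergodicity for Hecke eigenfunctions on compact congruence arithmetic surfaces. For arbitrary $X$, Anantharaman \cite{An} proved that the entropy is positive, and the bound $\frac12$ followed in \cite{AN}. Dyatlov and Jin \cite{DJ} proved that semiclassical measures have full support, using the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}. Half of the maximal entropy is really attained for quantum cat maps \cite{FND}, so going beyond it requires additional input. To our knowledge, no constant larger than $\frac12$ was known for any non-arithmetic hyperbolic surface.

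\subsubsection*{Random surfaces and random perturbations}
In a fixed spectral window with growing genus, quantum ergodicity is due to Le Masson and Sahlsten \cite{LS}, delocalisation bounds are proved in \cite{GLST,KT}, and Rudnick \cite{Ru} found the GOE number variance in a double limit. At high energy, Ingremeau and Vogel \cite{IV} improved sup norm bounds by adding a random pseudodifferential perturbation to the Laplacian. We borrow from that line of work the idea of averaging the phases of long trajectories. Here the operator remains the Laplacian of a hyperbolic metric, and the number of random parameters does not grow with the energy.

\subsection{Overview of the proof}

\subsubsection*{A polynomial inequality}
Let $\psi$ have frequency about $r$. Let $U$ be the propagator for a time $\tau$ equal to a small multiple of $\log r$, and let $A$ localise to a set of orbits of entropy at most $1-c$. We want $\langle A\psi,\psi\rangle$ to be small. The polynomial
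\[
z\longmapsto\big\langle(U(1-A+zA))^n\psi,\psi\big\rangle
\]
is essentially bounded by $1$ on the unit disc, and its derivative at $1$ has modulus $n|\langle A\psi,\psi\rangle|$. If its coefficients of degree at least $cn$ are negligible, Bernstein's inequality gives $|\langle A\psi,\psi\rangle|\le c+o(1)$.

Expanding into words in $A$ and $1-A$ goes back to \cite{An}; see also \cite{DJ}. Bounding a derivative by a degree is the mechanism of the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}, which \cite{HMT} brought to Weil--Petersson surfaces. The benefit here is that a fixed power of $r$ may be lost in estimating the coefficients, provided $t=n\tau$ is a large enough multiple of $\log r$.

\subsubsection*{Averaging over moduli space}
Each coefficient is an oscillating sum over geodesics of length $t$. Moving the surface by slightly more than $1/r$ changes their phases according to the gradients of their lengths. After averaging, only pairs of geodesics with almost equal gradients survive. The key estimate, Theorem \ref{thm:pairs}, says that there are far fewer than $e^t$ such pairs among the geodesics that often visit the low entropy set.

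To prove it we use positivity, as in the majorant principle for exponential sums \cite[Chapter 7]{Mo}, and cut each geodesic into blocks. Consecutive blocks interact through a difference quotient $J(u,s)$ of Eichler integrals. We show that the matrix $(e^{i\xi\cdot J(u,s)})$, for random $\xi$, satisfies an essentially optimal uncertainty principle (Theorem \ref{thm:fup}). Its moments count approximate linear relations between Eichler integrals; compare the role of additive energy in \cite{DZ}. On an admissible surface such a relation can be decoded scale by scale. At each scale, either some ray has few possible continuations, or two rays travel together.

\subsection*{Organisation of the paper}
Section \ref{sec:geo} proves the bound on pairs of geodesics, and Section \ref{sec:main} deduces the main theorems. The uncertainty principle is proved in Section \ref{sec:fup}, and only its statement is used elsewhere.

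\subsection*{Notation}
We identify $G=\mathrm{PSL}_2(\R)$, with a left-invariant metric, with the unit tangent bundle of $\HH$. The identity is the vector at $i$ tangent to the geodesic from $-1$ to $1$. We put $I^-=[-\frac32,-\frac12]$ and $I^+=[\frac12,\frac32]$.

The letter $C$ denotes absolute constants, which may vary. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $r\to\infty$ or $T\to\infty$. They may depend on all fixed parameters and on $X$, uniformly on compact subsets of Teichm\"uller space.

\section{Geometric estimates}\label{sec:geo}

In Sections \ref{sec:geo}, \ref{sec:master} and \ref{sec:entropy} we fix $c$ and $L$ as in Theorem \ref{thm:ae} and put
\begin{equation}\label{eq:param}
K_0=\lceil12/c\rceil+1,\quad n=\lceil10^8c^{-5}\rceil,\quad\ep=10^{-4}c^4,\quad\tau=\frac{\log r}{100K_0},\quad t=n\tau .
\end{equation}
Thus $K_0\le14/c$ and $t\ge7\cdot10^4c^{-4}\log r$. With $C$ large in Theorem \ref{thm:ae}, the triple $(L,n,\ep)$ satisfies the hypothesis of Theorem \ref{thm:fup}.

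\subsection{Background}

\subsubsection*{Moduli space}
Fix a closed surface $M$ of genus $g$. Teichm\"uller space is covered by countably many charts given by smooth families of hyperbolic metrics $\mm_\zeta$ on $M$, with $\zeta$ in an open subset of $\R^{6g-6}$. The Weil--Petersson measure has a smooth density in such a chart. We work in a compact part of one chart.

Let $X=(M,\mm_\zeta)=\Gamma\backslash\HH$, and let $Q$ be its space of holomorphic quadratic differentials. The derivative of the metric in the direction $\xi$ decomposes as
\[
\tfrac12\dot\mm_\xi=\operatorname{Re}q_\xi+\mathcal L_{Y_\xi}\mm ,
\]
where $Y_\xi$ is a vector field and $\xi\mapsto q_\xi$ is a real linear isomorphism onto $Q$ \cite{Tr}. We identify the complex dual $Q^*$ with Euclidean $\R^{6g-6}$ by $\xi\cdot\Phi=\operatorname{Re}\Phi(q_\xi)$. The gradient of the length of a unit speed geodesic segment $\cc$ is the vector $D(\cc)$ defined by
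\[
\xi\cdot D(\cc)=\frac12\int\dot\mm_\xi(\dot\cc,\dot\cc)\,ds .
\]
The term $\mathcal L_{Y_\xi}\mm$ contributes only at the two endpoints.

\subsubsection*{Eichler integrals}
The unit tangent field of the geodesic from $u$ to $s$ is the restriction of the holomorphic field $\vv_{u,s}(z)\partial_z$, where
\begin{equation}\label{eq:killing}
\vv_{u,s}(z)=\frac{(z-u)(z-s)}{u-s}=\frac{(z-u)^2}{u-s}+(z-u)=\frac{(z-s)^2}{u-s}-(z-s).
\end{equation}
Hence $\int q(\dot\cc,\dot\cc)\,ds=\int q\,\vv_{u,s}\,dz$. The latter integral is independent of the path and of the M\"obius coordinate. For $x\in I^\pm$, $u\in I^-$ and $s\in I^+$ define elements of $Q^*$ by
\begin{equation}\label{eq:ZJ}
Z(x)(q)=\int_i^xq(z)(z-x)^2\,dz,\qquad J(u,s)=\frac{Z(s)-Z(u)}{u-s}.
\end{equation}
The integral converges, since $q(z)=O((\operatorname{Im}z)^{-2})$.

\subsubsection*{Thin sets}
Fix a compact fundamental domain $\mathcal D$ in the universal cover of $M$. A set $\mathcal B\subset SX$ is \emph{thin} if there are at most $e^{(1-c)\tau}$ elements $\gamma\in\Gamma$ for which some geodesic segment of length $\tau$, with initial vector above $\mathcal B$, runs from $\mathcal D$ to $\gamma\mathcal D$. The aim of this section is the following estimate.

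\begin{thm}\label{thm:pairs}
Let $X$ be $L$-admissible, let $\mathcal B$ be thin, and let $\ww\subset\{0,\dots,n-1\}$ have at least $cn$ elements. Let $\mathcal C$ be a set of geodesic segments $\cc:[0,t]\to\HH$ that start in a set of diameter $O(1)$ and end at distinct points of one $\Gamma$-orbit. Suppose that $\dot\cc(k\tau)$ lies above $\mathcal B$ for all $\cc\in\mathcal C$ and $k\in\ww$. Then, for large $r$,
\[
\#\{(\cc_1,\cc_2)\in\mathcal C^2:\ |D(\cc_1)-D(\cc_2)|\le r^{-1/100}\}\le e^tr^{-40}.
\]
\end{thm}

\subsection{Cutting a geodesic into blocks}

Fix a $\Gamma$-invariant net in $G$, finite modulo $\Gamma$, whose mesh is a small absolute constant. Let $\cc$ be a geodesic and let $t_j=t_0+jT$ for $0\le j\le m$, where $m=O(1)$. Let $F_j$ be a point of the net closest to $\dot\cc(t_j)$. Put $o_j=F_ji$ and call $\alpha_j=F_{j-1}^{-1}F_j$ the $j$th \emph{letter}.

Let $u(\alpha_j)\in I^-$ and $s(\alpha_j)\in I^+$ be the endpoints of the rays from $i$ through $\alpha_j^{-1}i$ and $\alpha_ji$ respectively. Define $Z_j$ and $J_j$ by \eqref{eq:ZJ} with $q$ replaced by $F_j^*q$. They depend only on $\Gamma F_j$.

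\begin{lem}\label{lem:blocks}
Let $u,s$ be the endpoints of $\cc$. As functionals of $q$,
\[
\int_{o_0}^{o_m}q\,\vv_{u,s}\,dz=\sum_{j=1}^m\Lambda_j(\alpha_j)+\sum_{j=1}^{m-1}J_j\big(u(\alpha_j),s(\alpha_{j+1})\big)+O(Te^{-T}).
\]
The function $\Lambda_j$ depends only on $\Gamma F_{j-1}$ and $\Gamma F_j$, except that $\Lambda_1$ also depends on $F_0^{-1}u$ and $\Lambda_m$ on $F_m^{-1}s$, in a Lipschitz manner with constant $O(1)$.
\end{lem}

\begin{proof}
Let $\hat u,\hat s$ be the endpoints of the geodesic through $o_{j-1}$ and $o_j$. Choose coordinates with $\hat u=\infty$, $\hat s=0$ and $o_j=i$. Then $s=O(1)$, $1/u=O(e^{-T})$, and on the segment $[o_{j-1},o_j]$
\[
\vv_{u,s}=\frac{(1-z/u)(s-z)}{1-s/u}=s-z+\frac{z^2}u+O(e^{-T}|z|).
\]
The main term equals $\vv_{\hat u,s}+\vv_{u,\hat s}-\vv_{\hat u,\hat s}$. The error contributes $O(Te^{-T})$ to the integral over the segment. The integral of $q\,\vv_{\hat u,\hat s}$ depends only on the letter.

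In the coordinates given by $F_j$ we have $\hat u=u(\alpha_j)$. By \eqref{eq:killing}, the integral of $q\,\vv_{\hat u,s}$ is a function of the letter plus
\[
-\frac{Z_j(u(\alpha_j))}{u(\alpha_j)-F_j^{-1}s}+O(e^{-T}).
\]
In the coordinates given by $F_{j-1}$, the integral of $q\,\vv_{u,\hat s}$ is likewise a function of the letter plus
\[
\frac{Z_{j-1}(s(\alpha_j))}{F_{j-1}^{-1}u-s(\alpha_j)}+O(e^{-T}).
\]
For $0<j<m$ we have $F_j^{-1}s=s(\alpha_{j+1})+O(e^{-T})$ and $F_j^{-1}u=u(\alpha_j)+O(e^{-T})$. The two terms containing $Z_j$ therefore add up to the asserted value of $J_j$. We absorb the terms containing $Z_0$ and $Z_m$ into $\Lambda_1$ and $\Lambda_m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pairs}}

\emph{Choice of blocks.} Some residue class modulo $6$ contains at least $cn/6$ elements of $\ww$. At least $cn/12$ of the gaps between its consecutive elements are at most $24/c$. So one value $\ell\le24/c$, divisible by $6$, occurs as a gap at least $c^2n/48$ times. Put $K=\ell/2+1$ and $T=K\tau$. Then $4\le K\le K_0$ and $e^T\le r^{1/100}$.

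If $k,k+\ell\in\ww$, the time $(k+K)\tau$ has the following property: on each side of it, $[k'\tau,(k'+1)\tau]$ lies at distance between $T/2$ and $T$ for some $k'\in\ww$. Call a time with this property \emph{favourable}. Selecting a residue class modulo $K$, we find $t_j=t_0+jT$ with $0\le t_0<T$ and $t-T<t_m\le t$, such that at least $c^3n/1000$ of $t_1,\dots,t_{m-1}$ are favourable.

\emph{Classes.} Write the endpoint of $\cc\in\mathcal C$ as $\gamma z_0$, with $z_0$ fixed. Divide $\mathcal C$ into classes by specifying:
\begin{itemize}
\item the orbits $\Gamma F_0,\dots,\Gamma F_m$;
\item the elements $F_0$ and $\gamma^{-1}F_m$;
\item the elements $F_0^{-1}\dot\cc(t_0)$ and $F_m^{-1}\dot\cc(t_m)$, to precision $e^{-2T}$.
\end{itemize}
There are $O(e^{14T})$ classes. Within a class, the letters determine $\cc$. The difference between $D(\cc)$ and the integral in Lemma \ref{lem:blocks} is a function of the specified data, with Lipschitz constant $O(e^T)$ in the last item. Thus within a class
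\begin{equation}\label{eq:Sigma}
D(\cc)=\Sigma(\alpha)+O(Te^{-T}),\qquad\Sigma(\alpha)=\sum_{j=1}^m\Lambda_j(\alpha_j)+\sum_{j=1}^{m-1}J_j\big(u(\alpha_j),s(\alpha_{j+1})\big),
\end{equation}
where a constant has been absorbed into $\Lambda_1$.

If $\xi$ is a centred Gaussian vector with covariance $\delta^{-2}\mathrm{Id}$, then for any vectors $v_k$
\begin{equation}\label{eq:gauss}
\E\Big|\sum_ke^{i\xi\cdot v_k}\Big|^2=\sum_{k,l}e^{-|v_k-v_l|^2/2\delta^2}.
\end{equation}
Apply this to the $D(\cc)$ with $\delta=e^{-T}$, and use Cauchy--Schwarz over the classes. Pairs with $|D(\cc_1)-D(\cc_2)|>Te^{-T}$ contribute $o(1)$ in total. The count in the theorem is therefore at most $O(e^{28T})$ times the largest number, over classes, of pairs in one class with $|\Sigma(\alpha)-\Sigma(\alpha')|\le T^2e^{-T}$.

Fix a class and let $\mathcal A_j$ be the set of $j$th letters that occur in it. Apply \eqref{eq:gauss} again, now with $\delta=T^2e^{-T}$. All terms on its right are positive, so the number of pairs is at most
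\begin{equation}\label{eq:product}
2\,\E\Big|\sum_{\alpha\in\mathcal A_1\times\dots\times\mathcal A_m}e^{i\xi\cdot\Sigma(\alpha)}\Big|^2\le2|\mathcal A_1||\mathcal A_m|\ \E\prod_{j=1}^{m-1}\|M_j\|^2 .
\end{equation}
Here $M_j$ is the $\mathcal A_j\times\mathcal A_{j+1}$ matrix with entries $\exp(i\xi\cdot J_j(u(\alpha),s(\alpha')))$. The terms $\Lambda_j$ only insert diagonal unitary matrices between the $M_j$.

\emph{Counting letters.} Consider the letters in $\mathcal A_{j+1}$ for which $s(\alpha)$ lies in a given interval of length $e^{-\kappa}$, where $0\le\kappa\le T$. Starting from $F_j$, their geodesics stay within bounded distance of a single ray for time $\kappa$. By comparing volumes, there are $O(e^{T-\kappa})$ such letters.

Suppose that $t_j$ is favourable and $\kappa\le T/2$. These geodesics then pass through $\mathcal B$ at a prescribed time $t_j+\kappa'$, with $\kappa\le\kappa'\le T-\tau$. Count the translates of $\mathcal D$ visited at the times $t_j+\kappa'$, $t_j+\kappa'+\tau$ and $t_j+T$. This gives the better bound
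\[
O\big(e^{\kappa'-\kappa}\cdot e^{(1-c)\tau}\cdot e^{T-\kappa'-\tau}\big)=O(e^{T-\kappa-c\tau}).
\]
The same bounds hold for $u(\alpha)$, $\alpha\in\mathcal A_j$, by following the geodesics backwards.

One of $\kappa$ and $T-\kappa$ is always at most $T/2$. So the quantity $\mathfrak n$ of Theorem \ref{thm:fup} for the matrix $M_j$ is $O(e^T)$ in general, and $O(e^{T-c\tau})$ if $t_j$ is favourable. Since $m\le n$, H\"older's inequality and Theorem \ref{thm:fup} bound \eqref{eq:product} by
\[
O(e^{6T})\exp\big((1+4\ep)t-c\tau\cdot c^3n/1000\big)=O(e^{6T})\exp\big(t-6\cdot10^{-4}c^4t\big)=O(e^{6T}e^tr^{-42}).
\]
As $e^{34T}\le r^{0.34}$, the theorem follows.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The master inequality}\label{sec:master}

Let $r$ be a large integer, and put $h=1/r$, $E=r^2+\frac14$ and $R=r^{1/50}$. We use symbols $b$ supported in a fixed compact subset of $T^*M$ and satisfying $\partial^\alpha b=O(r^{|\alpha|/10})$. We choose the quantisation $\Op=\Op_h$ with kernels supported so close to the diagonal that operators lift to $\HH$. From the standard calculus \cite{Zw} we use the bound $\|z+\Op(b)\|\le\sup|z+b|+o(1)$ for constants $z$, the G\aa rding inequality, Egorov's theorem up to time $\tau$, and the expansion of $\Op(b)$ on Lagrangian states.

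Fix $X=(M,\mm_\zeta)$. For $|\xi|\le2R$ let $X_\xi=(M,\mm_{\zeta+\xi/r})$, with Laplacian $\Delta_\xi$.

\begin{prop}\label{prop:master}
Let $X$ be $L$-admissible, and let $0\le b\le1$ be a symbol whose support meets $SX$ in a thin set. For all $\xi$ in the ball $|\xi|\le R$, outside a set of relative measure $O(r^{-2})$, every normalised eigenfunction $\psi$ of $X_\xi$ with $|\sqrt{\lambda-1/4}-r|\le1$ satisfies
\[
|\langle\Op(b)\psi,\psi\rangle|\le c+o(1).
\]
\end{prop}

Put $A=\Op(b)$ and $U=\exp(-i\tau(\Delta_\xi-E)/2r)$. For $\ww\subset\{0,\dots,n-1\}$ define
\[
F_\ww=UA_{n-1}\cdots UA_1UA_0,\qquad A_k=\begin{cases}A,&k\in\ww,\\1-A,&k\notin\ww.\end{cases}
\]
We first apply $F_\ww$ to a plane wave of the unperturbed surface $X$. Choose any upper half-plane coordinate $z=x+iy$ on its universal cover. Let $p_*$ denote summation over $\Gamma$, and let $\chi$ be a smooth cutoff within bounded distance of $i$, with bounded derivatives. Write $D_s(z)=D(\cc)$, where $\cc$ is the downward vertical segment of length $s$ ending at $z$.

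\begin{lem}\label{lem:wkb}
Let $|r'-r|\le R^2$. For every $N$,
\[
F_\ww\,p_*\big(\chi y^{\frac12-ir'}\big)=p_*\big(y^{\frac12-ir}e^{i\xi\cdot D_t}f\big)+O_{L^2}(r^{-N}),
\]
where $f=f(z,\xi)$ satisfies $(R\partial_\xi)^\alpha f=O(1)$ for all $\alpha$. Moreover $f$ vanishes unless the vertical segment $\cc$ of length $t$ ending at $z$ starts in $\operatorname{supp}\chi$ and has $\dot\cc(k\tau)$ above $\operatorname{supp}b$ for all $k\in\ww$.
\end{lem}

\begin{proof}
This is the WKB construction of \cite{An,NZ}, with a parameter. Call $f$ \emph{tame} if applying any $j$ of the fields $y\partial_x,y\partial_y$, and any number of the $R\partial_{\xi_k}$, gives a function that is $O(r^{j/10})$. The initial amplitude $\chi y^{-i(r'-r)}$ is tame.

For $s\ge0$, the substitution $y\mapsto e^sy$ commutes with $y\partial_y$ and multiplies $y\partial_x$-derivatives by $e^{-s}$. It therefore preserves tameness uniformly in $s$. For the same reason, all derivatives of $D_s$ along these two fields are $O(1+s)$.

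Put $V=\frac12\dot\mm_\xi(y\partial_y,y\partial_y)$. A direct computation gives
\[
y^{-\frac12+ir}\,\frac{\Delta_\xi-E}{2r}\,y^{\frac12-ir}=iy\partial_y-V+r^{-1}\mathcal E .
\]
Here $\mathcal E$ is a second order operator in $y\partial_x,y\partial_y$ whose coefficients, with all the above derivatives, are $O(R^2)$. Also $(\partial_s-y\partial_y)(\xi\cdot D_s)=V$. Hence $y^{\frac12-ir}e^{i\xi\cdot D_s}f$ solves the Schr\"odinger equation with generator $(\Delta_\xi-E)/2r$ exactly when
\[
(\partial_s-y\partial_y)f=-ir^{-1}e^{-i\xi\cdot D_s}\mathcal E\big(e^{i\xi\cdot D_s}f\big).
\]
For $s\le t$ and tame $f$, the right side is $r^{-3/4}$ times a tame function, and its support lies in that of $f$. We solve by iteration along the vertical lines. Each iteration gains $r^{-1/2}$, so finitely many give a tame solution up to any prescribed power of $r$. Its support is transported downwards at unit speed.

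At time $k\tau$ we apply $A_k$. The action of $A$ on this Lagrangian state is an asymptotic series, in decreasing powers of $r$, of differential operators applied to the amplitude. Their coefficients are linear in the derivatives of $b$ at the downward unit covector. A truncation of the series is again $y^{\frac12-ir}e^{i\xi\cdot D_s}$ times a tame function, supported where that covector lies in $\operatorname{supp}b$.

All remainders are arbitrarily high negative powers of $r$, supported in regions of area $O(e^t)=r^{O(1)}$. They remain negligible after applying $p_*$. Duhamel's formula on $X_\xi$, and the boundedness of the $O(1)$ factors of $F_\ww$, complete the proof.
\end{proof}

\begin{lem}\label{lem:mean}
Under the hypotheses of Proposition \ref{prop:master}, if $|\ww|\ge cn$ then the mean of $\|F_\ww\,p_*(\chi y^{\frac12-ir'})\|^2$ over $|\xi|\le R$ is $O(r^{-40})$.
\end{lem}

\begin{proof}
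At a given point of $X$, the main term in Lemma \ref{lem:wkb} is a sum over a family $\mathcal C$ as in Theorem \ref{thm:pairs}, and $y^{1/2}=O(e^{-t/2})$ in each term. Expand the square, multiply by a smooth cutoff in $\xi/R$, and integrate by parts in $\xi$. For every $N$ the mean square is
\[
O(e^{-t})\sum_{\cc_1,\cc_2\in\mathcal C}\big(1+R|D(\cc_1)-D(\cc_2)|\big)^{-N}.
\]
Since $|\mathcal C|=r^{O(1)}$, the pairs with $|D(\cc_1)-D(\cc_2)|>r^{-1/100}$ are negligible. Theorem \ref{thm:pairs} bounds the others. Now integrate over $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:master}]
Take a finite partition of unity $\chi_j$ on $X$, supported in embedded discs. We claim that
\begin{equation}\label{eq:freq}
\|(\Delta_0-E)^k(\chi_j\psi)\|=O((rR)^k)\quad\text{for every }k .
\end{equation}
Indeed $h^2(\Delta_0-E)\psi=hR\,\mathcal P\psi$, where $\mathcal P$ is a semiclassical differential operator with uniformly smooth coefficients. The commutator of $h^2\Delta_0$ with such an operator is $h$ times another one, and all such operators map $\psi$ to $O_{L^2}(1)$ by elliptic regularity. Induction gives \eqref{eq:freq}.

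Lift $\chi_j\psi$ to $\HH$ and expand it by the Helgason--Fourier transform \cite{He}. This writes it as a superposition of plane waves, each of the form $y^{\frac12-ir'}$ in a suitable coordinate, and is an isometry onto its image in $L^2$ of the Plancherel measure. By \eqref{eq:freq}, the frequencies $|r'-r|>R^2$ contribute $O(r^{-N})$ for every $N$. The remaining plane waves have Plancherel measure $O(r^2)$. Multiply the expansion by a cutoff $\chi_j'$ equal to $1$ on $\operatorname{supp}\chi_j$. Cauchy--Schwarz gives
\[
\sum_{|\ww|\ge cn}\|F_\ww\psi\|^2=O(\mathcal Z(\xi))+o(1),
\]
where $\mathcal Z(\xi)$ is the sum over $j$ and $\ww$ of the integral of $\|F_\ww\,p_*(\chi_j'y^{\frac12-ir'})\|^2$ over the remaining plane waves. It does not depend on $\psi$, and its mean is $O(r^{-38})$ by Lemma \ref{lem:mean}. So $\mathcal Z(\xi)\le r^{-1}$ outside a set of relative measure $O(r^{-2})$.

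For such $\xi$ consider the polynomial
\[
\pi(z)=\big\langle(U(1-A+zA))^n\psi,\psi\big\rangle=\sum_\ww z^{|\ww|}\langle F_\ww\psi,\psi\rangle .
\]
For $|z|\le1$ we have $|1-b+zb|\le1$, hence $|\pi(z)|\le1+o(1)$. The coefficients of degree at least $cn$ are $o(1)$, and $n$ is fixed. Bernstein's inequality says that a polynomial $\pi_0$ of degree at most $k$ satisfies $|\pi_0'(1)|\le k\max_{|z|=1}|\pi_0|$. Applied to the remaining part of $\pi$, it gives $|\pi'(1)|\le cn+o(1)$. Finally, $\psi$ is an eigenvector of the unitary operator $U$, so $|\pi'(1)|=n|\langle A\psi,\psi\rangle|$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:ae} and \ref{thm:main}}\label{sec:entropy}

\begin{proof}[Proof of Theorem \ref{thm:ae}]
Identify all the unit cotangent bundles with $(T^*M\setminus0)/\R_+$. Fix a countable set of smooth real functions on it that is dense in the uniform norm. For such a function $a$, let $a_\tau^X=\frac1\tau\int_0^\tau a\circ\varphi_s\,ds$ be its average under the flow of $X$. Let $\Theta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1-3c]$ and to $0$ on $[1-2c,\infty)$. Let $b^X$ be $\Theta(a_\tau^X)$ times a fixed cutoff equal to $1$ near the unit cotangent bundles. This is a symbol of the class used above.

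For each integer $r$, choose a maximal $R/r$-separated set of admissible surfaces in the compact part of the chart. The balls of radius $R/r$ about these centres cover the admissible surfaces and overlap boundedly. For each centre $X$ for which $b^X$ has thin support, discard the exceptional set of Proposition \ref{prop:master}. The discarded measure is $O(r^{-2})$. By the Borel--Cantelli lemma, almost every admissible $X'$ is, for each $a$, discarded for only finitely many $r$. Fix such an $X'$.

Suppose that $X'$ has a semiclassical measure $\mu$ with $h_{KS}(\mu)<1-4c$. Entropy is upper semicontinuous for the geodesic flow. The dual variational principle \cite[Theorem 9.12]{Wa} therefore provides $a$ in our countable set such that $\int a\,d\mu<1-4c$ and $-a$ has negative topological pressure. For large $\tau$ the latter implies
\begin{equation}\label{eq:kraft}
\sum_{\gamma}\sup\exp(-\tau a_\tau^{X'})\le1,
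\end{equation}
the supremum being over segments of length $\tau$ from $\mathcal D$ to $\gamma\mathcal D$. In particular $a_\tau^{X'}\ge0$ everywhere.

Let $\psi$ run through eigenfunctions defining $\mu$. Choose an integer $r$ within $1$ of $\sqrt{\lambda-1/4}$, and a centre $X$ within $R/r$ of $X'$. Up to time $\tau$ the two flows differ by $O(e^{2\tau}R/r)=o(1)$. By \eqref{eq:kraft}, at most $e^{(1-2c+o(1))\tau}$ elements $\gamma$ arise from segments with $a^X_\tau\le1-2c$. So $b^X$ has thin support, and for large $r$
\[
|\langle\Op(b^X)\psi,\psi\rangle|\le c+o(1).
\]
By Egorov's theorem on $X'$, the expectation of $a$ in the state $\psi$ differs by $o(1)$ from that of $a_\tau^{X'}$, and hence from that of $a_\tau^X$; the same cutoff is understood throughout. Pointwise,
\[
a_\tau^X\ge(1-3c)\big(1-\Theta(a_\tau^X)\big)-o(1).
\]
The G\aa rding inequality gives $\int a\,d\mu\ge(1-3c)(1-c)>1-4c$, a contradiction. Countably many compact parts of charts cover Teichm\"uller space, so the theorem follows.
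\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $4c=(\log g)^{-1/9}$ and $L=Cc^{-4}\log(1/c)$. Then $L\to\infty$ and $L^2=o(\log g)$. By Mirzakhani \cite[Theorem 4.2]{Mi}, the systole is less than $1/L$ with probability $O(L^{-2})$, uniformly in $g$. By Monk and Thomas \cite{MT}, with probability tending to $1$, the closed geodesics shorter than $\frac1{10}\log g$ are simple and lie in disjoint embedded collars of width at least $\frac1{10}\log g$. Thus $X$ is $L$-admissible with probability tending to $1$, and Theorem \ref{thm:ae} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:que}}

We need a form of the uniqueness of the measure of maximal entropy that is uniform in the surface.

\begin{lem}\label{lem:ld}
For $0<\eta<1$ there is $\beta>0$ with the following property. Let $X$ be a closed hyperbolic surface with $\lambda_1\ge\frac15$, let $a:SX\to[-1,1]$ be $1$-Lipschitz, and let $\nu$ be ergodic with $\int a\,d\nu\ge\int a\,d\mu_L+\eta$. Then $h_{KS}(\nu)\le1-\beta$.
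\end{lem}

\begin{proof}
The constants $C_\eta,c_\eta>0$ below depend only on $\eta$. Let $\mathcal K$ be right convolution by a smooth symmetric probability density on $G$, supported in the ball of radius $\eta/10$ and positive on the closed ball of radius $\eta/20$. By the decay of matrix coefficients \cite{Ra}, the operator $\mathcal K\varphi_\ell^*\mathcal K$ has norm at most $C_\eta e^{-\ell/C}$ on functions of mean zero. As $|\mathcal Ka-a|\le\eta/10$, Chebyshev's inequality shows that
\[
\mathcal B=\Big\{\frac1\ell\int_0^\ell a\circ\varphi_s\,ds>\int a\,d\mu_L+\frac\eta2\Big\}
\]
has Liouville measure at most $C_\eta/\ell$.

Consider the Markov chain $w_j$ on $G$ that flows for time $\ell$ and then jumps according to $\mathcal K$, started uniformly in a large fixed ball. Its transition operator $\mathcal P$ on $L^2(SX)$ satisfies $\|1_{\mathcal B}\mathcal P^k1_{\mathcal B}\|\le C_\eta/\ell$ for $k\ge2$. The probability that at least $\eta m/10$ of $w_0,\dots,w_{m-1}$ lie above $\mathcal B$ is therefore
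\begin{equation}\label{eq:upper}
O(1)\,2^m(C_\eta/\ell)^{\eta m/20},\qquad m\to\infty .
\end{equation}

By the ergodic theorem and Katok's entropy formula \cite{Ka}, there are at least $e^{(h_{KS}(\nu)-o(1))m\ell}$ elements $\gamma$ for which some segment of length $m\ell$ from $\mathcal D$ to $\gamma\mathcal D$ has $a$-average at least $\int a\,d\mu_L+0.9\eta$. Choose one segment for each $\gamma$. A Bowen ball in $G$ of length $\ell$ and radius $\eta/100$ has measure at least $c_\eta e^{-\ell}$. So with probability at least $(c_\eta e^{-\ell})^m/O(1)$, each $w_j$ lies in the Bowen ball of the corresponding point of the segment. When this happens, at least $\eta m/10$ of the $w_j$ lie above $\mathcal B$.

These events have overlap $O(1)$, since $w_{m-1}$ determines $\gamma$ up to $O(1)$ choices. Comparing with \eqref{eq:upper} gives
\[
(h_{KS}(\nu)-1)\ell\le\log(2/c_\eta)-\frac\eta{20}\log(\ell/C_\eta).
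\]
Choose $\ell=\ell(\eta)$ so that the right side is at most $-1$, and take $\beta=1/\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:que}]
By \cite{AM} or \cite[Theorem 1.1]{HMT}, $\lambda_1\ge\frac15$ with probability tending to $1$. Apply Lemma \ref{lem:ld} to $\pm a$, with $\eta/2$ in place of $\eta$. Entropy is the average of the entropies of the ergodic components. Hence the components $\nu$ of $\mu$ with $|\int a\,d\nu-\int a\,d\mu_L|\ge\eta/2$ have total weight at most $(1-h_{KS}(\mu))/\beta$. Theorem \ref{thm:main} gives
\[
\Big|\int a\,d\mu-\int a\,d\mu_L\Big|\le\frac\eta2+\frac2\beta(\log g)^{-1/9},
\]
which is at most $\eta$ for large $g$.
\end{proof}

\section{An uncertainty principle for Eichler integrals}\label{sec:fup}

For a finite multiset $P\subset\R$, let $\nn_P(\ell)$ be the largest number of its points in an interval of length $\ell$. The following estimate was used in Section \ref{sec:geo}. It holds for every admissible surface, and uniformly over the choice of upper half-plane coordinate used to define $Z$ and $J$.

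\begin{thm}\label{thm:fup}
Let $n\ge2$, $0<\ep<\frac1{10}$ and $L\ge C\ep^{-1}\log(n/\ep)$, and let $X$ be $L$-admissible. Let $P^\pm\subset I^\pm$ be nonempty multisets with $O(e^T)$ elements, and put
\[
\mathfrak n=\max_{0\le\kappa\le T}\nn_{P^-}(e^{-\kappa})\,\nn_{P^+}(e^{\kappa-T}).
\]
Let $\xi$ be a centred Gaussian vector with covariance $T^{-4}e^{2T}\mathrm{Id}$, and let $M$ be the $P^-\times P^+$ matrix with entries $e^{i\xi\cdot J(u,s)}$. Then, for large $T$,
\[
\E\|M\|^{2n}\le e^{4T}\big(e^{4\ep T}\mathfrak n\big)^n .
\]
\end{thm}

\subsection{Preliminaries}

An interval is \emph{dyadic} if it arises from $I^-$ or $I^+$ by repeated bisection. Its \emph{tip} is $y_I=(\text{midpoint of }I)+i|I|$. For $x\in I$, the \emph{ray} of $x$ is the geodesic $[y_I,x)$. In this section \emph{near} means within a distance bounded by an absolute constant.

Given $p\in\HH$, the points of $I$ whose rays pass near $p$ are covered by at most $C$ dyadic subintervals of length between $\frac12e^{-d(y_I,p)}|I|$ and $e^{-d(y_I,p)}|I|$. We call these the intervals \emph{behind} $p$. Their tips are near $p$, and the rays of all their points pass near $p$, with a larger constant.

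We write $(a|x)_y$ for the Gromov product. The geodesics from $y$ to $a$ and to $x$ remain near one another for this length.

For $x\in I$, split the integral defining $Z$ at the tip:
\begin{equation}\label{eq:split}
Z(x)\in W_I+\tau_{I,x},\qquad\tau_{I,x}(q)=\int_{y_I}^xq(z)(z-x)^2\,dz .
\end{equation}
Here $W_I\subset Q^*$ is spanned by the three functionals $\int_i^{y_I}q(z)z^k\,dz$, $k=0,1,2$. It does not depend on $x$. We test functionals against the Poincar\'e series
\[
q_a=\sum_{\gamma\in\Gamma}\gamma^*q_a^0,\qquad q_a^0=\frac{(\operatorname{Im}a)^2}{(z-\bar a)^4}\,dz^2,\qquad a\in\HH .
\]
Up to a factor of modulus one, $\gamma^*q_a^0$ equals $q^0_{\gamma^{-1}a}$. In particular $|\Phi(q_a)|$ is $\Gamma$-invariant in $a$, and it is $O(|\Phi|)$.

\begin{lem}\label{lem:test}
For $x\in I$ and $a\in\HH$,
\[
C^{-1}\le\frac{|\tau_{I,x}(q_a^0)|}{|I|\exp\big((a|x)_{y_I}-2d(y_I,a)\big)}\le C .
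\]
If the injectivity radius at $a$ is at least $10L$, then at most one point of $\Gamma a$ is at distance less than $10L$ from $y_I$. All the other points together contribute at most $|I|e^{-9L}$ to $|\tau_{I,x}(q_a)|$.
\end{lem}

\begin{proof}
Write $y=y_I$ and $d=d(y,a)$. The substitution $w=(z-x)/(z-\bar a)$ gives
\[
|\tau_{I,x}(q_a^0)|=\frac{(\operatorname{Im}a)^2|y-x|^3}{3|x-a|\,|y-\bar a|^3}.
\]
Now $|y-x|$ is comparable to $|I|$, and $|y-\bar a|^2=4|I|\operatorname{Im}a\,\cosh^2(d/2)$. By the formula for the Busemann function, $|I|\operatorname{Im}a/|x-a|^2$ is comparable to $e^{2(a|x)_y-d}$. This proves the first assertion.

The points of $\Gamma a$ are $20L$-separated. By comparing areas, at most $Ce^{d-k}$ of them have distance from $y$ in $[d,d+1]$ and Gromov product in $[k,k+1]$. Summing over $0\le k\le d+1$ and $d\ge10L$ gives at most $C|I|Le^{-10L}$.
\end{proof}

\subsection{Counting approximate linear relations}

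The next proposition is the main step. It says that a relation between $N$ Eichler integrals leaves at most half of their visible digits free.

\begin{prop}\label{prop:relations}
Let $N\le2n$, and let $X,L,\ep$ be as in Theorem \ref{thm:fup}. For $1\le j\le N$, let $P_j$ be a finite multiset in $I^-$ or in $I^+$, and let $0<\sigma_j\le1$. Let $W_0\subset Q^*$ be a subspace of dimension at most $2$. Call $(x_j)\in\prod P_j$ a \emph{solution} if there are real numbers $\theta_j$ with $\sigma_j\le|\theta_j|\le2\sigma_j$ and
\[
\operatorname{dist}\Big(\sum_j\theta_jZ(x_j),\,W_0\Big)\le T^3e^{-T}.
\]
For large $T$, the number of solutions is at most
\[
e^{\ep NT}\prod_{j=1}^N|P_j|^{1/2}\ \nn_{P_j}\big(e^{-(1-\ep)T}/\sigma_j\big)^{1/2}.
\]
\end{prop}

\begin{proof}
We construct a tree whose nodes are tuples $\mathbf I=(I_1,\dots,I_N)$ of dyadic intervals. The root has $I_j=I^\pm$. Each solution in a node will lie in one of its children, and we discard nodes containing no solution. Put
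\[
\omega(\mathbf I)=\prod_j|P_j\cap I_j|^{1/2},\qquad\sss_j=\sigma_j|I_j|,\qquad\sss=\max_j\sss_j .
\]
A node is a leaf if $\sss\le e^{-(1-\ep)T}$. A node has \emph{cost} at most $\Lambda$ if the sum of $\omega$ over its children is at most $\Lambda\omega(\mathbf I)$. A leaf contains at most
\[
\prod_j|P_j\cap I_j|\le\omega(\mathbf I)\prod_j\nn_{P_j}\big(e^{-(1-\ep)T}/\sigma_j\big)^{1/2}
\]
solutions. It therefore suffices to construct a finite tree in which the product of the costs along every branch is at most $e^{\ep NT}$.

Consider a node that is not a leaf. Write $y_i=y_{I_i}$, and choose $j$ with $\sss_j=\sss$. For a solution in this node, ray $i$ means $[y_i,x_i)$.

\medskip
\emph{Thick nodes.} Suppose that the injectivity radius at $y_j$ is at least $20L$. Then each tip has at most one $\Gamma$-translate within $3L$ of $y_j$. Let $W=W_0+\sum_iW_{I_i}$, so that $\dim W\le3N+2$. By \eqref{eq:split}, any solution satisfies
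\begin{equation}\label{eq:inW}
\Phi:=\sum_i\theta_i\tau_{I_i,x_i}\in W+O(T^3e^{-T}).
\end{equation}
For large $T$ the error is negligible compared with $\sss e^{-2L}$.

Let $\Omega$ be the set of points with injectivity radius at least $10L$ and at distance at least $0.9L$ from all translates of all tips. There is a set $\Omega_0\subset\Omega$ of at most $3N+2$ points such that
\begin{equation}\label{eq:cramer}
|w(q_a)|\le\sum_{a'\in\Omega_0}|w(q_{a'})|\qquad(w\in W,\ a\in\Omega).
\end{equation}
To see this, take a basis of the space of functions $a\mapsto w(q_a)$ on $\Omega$. Choose the points to maximise the modulus of the determinant of its values, which is possible since $\Omega$ is compact modulo $\Gamma$, and apply Cramer's rule. The set $\Omega_0$ depends only on the node.

Say that ray $i$ is \emph{felt} at $a\in\Omega$ if $|\theta_i\tau_{I_i,x_i}(q_a)|\ge\sss e^{-1.005L}$. By Lemma \ref{lem:test}, there is then a unique translate $a'$ of $a$ at distance $d<10L$ from $y_i$, and $k=(a'|x_i)_{y_i}$ satisfies $2d-k\le1.01L$. Since $d\ge0.9L$ and $k\le d$,
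\begin{equation}\label{eq:felt}
0.9L\le d\le1.01L,\qquad k\ge d-0.11L .
\end{equation}
The same lemma gives $\sss_i\ge e^{-2L}\sss$.

Fix a solution, and let $a$ be the point of ray $j$ at distance $L$ from $y_j$. One of three cases occurs.

\smallskip
(a) \emph{Some translate $y'$ of a tip, within $3L$ of $y_j$, has $(y'|a)_{y_j}\ge L/10$.} Then ray $j$ passes near the point of $[y_j,y']$ at distance $L/10$ from $y_j$. We create children by replacing $I_j$ with the intervals behind these points. There are at most $CN$ such children.

\smallskip
If (a) fails then $a\in\Omega$. Indeed the injectivity radius at $a$ is at least $19L$. Moreover $d(y',a)\ge L-(y'|a)_{y_j}>0.9L$ for translates $y'$ within $3L$ of $y_j$, and the other translates are at distance at least $2L$ from $a$.

\smallskip
(b) \emph{Case (a) fails and no ray $i\ne j$ is felt at $a$.} Lemma \ref{lem:test} gives $|\theta_j\tau_{I_j,x_j}(q_a)|\ge\sss e^{-L}/C$. Our lower bound on $L$ makes $CN^2e^{-0.005L}$ as small as we wish. Hence $|\Phi(q_a)|\ge\sss e^{-L}/C$. By \eqref{eq:inW} and \eqref{eq:cramer}, $|\Phi(q_{a_0})|\ge\sss e^{-L}/(CN)$ for some $a_0\in\Omega_0$. So some ray $i$ is felt at $a_0$.

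By \eqref{eq:felt}, that ray passes near the point at distance $L/2$ from $y_i$ in the direction of the translate of $a_0$ closest to $y_i$. For each $a_0\in\Omega_0$ and each $i$ with $\sss_i\ge e^{-2L}\sss$ for which this translate satisfies the first condition in \eqref{eq:felt}, we replace $I_i$ with the intervals behind this point. There are at most $CN^2$ such children.

\smallskip
(c) \emph{Case (a) fails and some ray $i\neq j$ is felt at $a$.} By \eqref{eq:felt}, some translate $y'=\gamma y_i$ is within $1.01L$ of $a$. It is within $3L$ of $y_j$, so $\gamma$ is determined by $i$. As (a) fails, the last $0.9L$ of the segment $[y',a]$ is near ray $j$. By \eqref{eq:felt}, all but its last $0.11L$ is near the $\gamma$-translate of ray $i$. Both rays therefore pass near the point of ray $j$ at distance $L/2$ from $y_j$.

Fix a maximal $1$-separated set of points $p$ on the circle of radius $L/2$ about $y_j$. For each $i$ and $p$, we simultaneously replace $I_j$ with an interval behind $p$ and $I_i$ with an interval behind $\gamma^{-1}p$. Let $B_j(p)$ and $B_i(p)$ be the unions of these intervals. Any one ray passes near at most $CL$ of the points $p$. By Cauchy--Schwarz,
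\[
\sum_p|P_j\cap B_j(p)|^{1/2}|P_i\cap B_i(p)|^{1/2}\le CL\,|P_j\cap I_j|^{1/2}|P_i\cap I_i|^{1/2}.
\]
These children contribute at most $CNL$ to the cost.

\smallskip
Every child has weight at most that of its parent, so a thick node has cost at most $CN^2L$. In each child, an interval of length at least $e^{-2L}\sss\ge e^{-T}$ has shrunk by a factor of at least $e^{L/10}$. A branch therefore contains at most $N(10T/L+1)$ thick nodes.

\medskip
\emph{Thin nodes.} Suppose instead that some nontrivial element of $\Gamma$ moves $y_j$ by less than $40L$. Its translation length lies between $1/L$ and $40L$, so its axis $\mathcal X$ is within $21L$ of $y_j$. Follow ray $j$ to the first point $p$ at which either $d(p,\mathcal X)=23L$ or $d(p,y_j)=L^2$. Then $d(p,y_j)\ge2L$, and $p$ lies in a region whose unit neighbourhood has area at most $CL^2e^{23L}$. We replace $I_j$ with the intervals behind the points of a unit net in this region. The cost is at most $e^{24L}$.

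We claim that $I_j$ shrinks by a factor of at least $e^{L^2/2}$ between two thin nodes of a branch at which the same index $j$ is chosen. This is clear if $d(p,y_j)=L^2$. Otherwise, by convexity, the distance to $\mathcal X$ increases along the ray after $p$, so all later tips are more than $21L$ from $\mathcal X$. The next thin node then involves another axis. By admissibility, its tip is at least $3L^2-42L$ from $y_j$. This proves the claim, and so a branch contains at most $N(2T/L^2+1)$ thin nodes.

\medskip
The product of the costs along a branch is thus at most
\[
(CN^2L)^{N(10T/L+1)}\exp\big(24LN(2T/L^2+1)\big).
\]
For $L\ge C\ep^{-1}\log(n/\ep)$ and large $T$, this is at most $e^{\ep NT}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fup}}

In a moment of $M$, the coefficient of $Z(x_k)$ is small when the two neighbours of $x_k$ are close together. We remove these terms by passing to non-backtracking paths. This is a standard device in random matrix theory (see for example \cite{BBK}), and we need an elementary block version.

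\begin{lem}\label{lem:nb}
Let $H=(H_{vw})$ be a Hermitian block matrix whose block rows have norm at most $\sigma$, where $\sigma\le\|H\|$. Let $B$ be the block matrix obtained by summing $H_{v_0v_1}\cdots H_{v_{n-1}v_n}$ over paths with $v_{k-1}\ne v_{k+1}$ for $0<k<n$. Then $\|H\|\le2^n\sigma$ or $\|H\|^n\le2\|B\|$.
\end{lem}

\begin{proof}
By inclusion and exclusion, $B=\sum_S(-1)^{|S|}B_S$, where $S\subset\{1,\dots,n-1\}$ and $B_S$ is the sum over paths with $v_{k-1}=v_{k+1}$ for $k\in S$. Thus $B_\emptyset=H^n$. Each $B_S$ is a product of matrices $H^{(\ell)}$, where $H^{(\ell)}$ sums over paths that move back and forth $\ell$ times along one edge. We claim that $\|H^{(\ell)}\|\le\sigma^\ell$ for $\ell\ge2$.

For even $\ell$ the matrix is block diagonal, with blocks $\sum_w(H_{vw}H_{vw}^*)^{\ell/2}\le\sigma^\ell$. For odd $\ell$ its blocks are $H_{vw}C_{vw}H_{vw}$ with $\|C_{vw}\|\le\sigma^{\ell-2}$. Hence, by Cauchy--Schwarz,
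\[
|\langle H^{(\ell)}y,x\rangle|\le\sigma^{\ell-2}\sum_{v,w}\|H_{vw}^*x_v\|\,\|H_{vw}y_w\|\le\sigma^\ell\|x\|\|y\| .
\]
It follows that $\|H\|^n\le\|B\|+2^{n-1}\sigma\|H\|^{n-1}$, which implies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fup}]
Let $\rho$ be a power of $\frac12$ with $\frac12e^{-\ep T}\le\rho\le e^{-\ep T}$. Consider dyadic intervals $I\subset I^-$ and $I'\subset I^+$ whose lengths are powers of $\rho$, and let $M_{I,I'}$ be the corresponding submatrix of $M$. If $|I||I'|\le e^{-T}$, then
\begin{equation}\label{eq:base}
\|M_{I,I'}\|^2\le|P^-\cap I|\,|P^+\cap I'|\le\mathfrak n .
\end{equation}

Otherwise, divide each of $I$ and $I'$ into $1/\rho$ equal parts. Sorting the parts by the parity of their position splits $M_{I,I'}$ into four block matrices. Apply Lemma \ref{lem:nb} to the Hermitian dilation of each. Its block rows are submatrices of matrices $M_{I,I'}$, or of their adjoints, in which one interval has been shortened by the factor $\rho$. After at most $1/\ep+1$ repetitions we reach \eqref{eq:base}. Consequently
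\begin{equation}\label{eq:recursion}
\|M\|^{2n}=O\Big(\mathfrak n^n+\sum\|B\|_{HS}^2\Big),
\end{equation}
where the sum has $O(e^T)$ terms, one for each pair with $|I||I'|>e^{-T}$ and each choice of parities.

Fix one term. Expanding it and taking the expectation gives
\[
\E\|B\|_{HS}^2=\sum_{(x_k)}\exp\Big(-\frac{|\Psi|^2}{2T^4e^{-2T}}\Big),\qquad\Psi=\sum_{k\in\mathbb Z/2n}(-1)^k\,\frac{Z(x_k)-Z(x_{k+1})}{x_k-x_{k+1}} .
\]
The sum is over cycles alternating between $P^-\cap I$ and $P^+\cap I'$. For $k\ne0,n$, the points $x_{k-1}$ and $x_{k+1}$ lie in distinct parts of the same parity. Cycles with $|\Psi|>T^3e^{-T}$ contribute $o(1)$ in total.

We have $\Psi=\sum_k\theta_kZ(x_k)$, where
\[
|\theta_k|=\frac{|x_{k+1}-x_{k-1}|}{|x_k-x_{k+1}|\,|x_k-x_{k-1}|}\le1 .
\]
For $k\ne0,n$, this is at least $\rho|I'|/9$ if $x_k\in I$, and at least $\rho|I|/9$ if $x_k\in I'$. Fix $x_0$ and $x_n$, in $O(e^{2T})$ ways, and let $W_0$ be the span of $Z(x_0)$ and $Z(x_n)$. Fix the remaining $|\theta_k|$ up to a factor of $2$, in $O(T^{2n})$ ways. Then Proposition \ref{prop:relations} applies with $N=2n-2$.

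Since $\nn_P(\Lambda\ell)\le\lceil\Lambda\rceil\nn_P(\ell)$, a point in $I$ contributes to its bound a factor
\[
O(e^{\ep T})\,\nn_{P^-}(|I|)^{1/2}\,\nn_{P^-}(e^{-T}/|I'|)^{1/2}.
\]
A point in $I'$ contributes
\[
O(e^{\ep T})\,\nn_{P^+}(|I'|)^{1/2}\,\nn_{P^+}(e^{-T}/|I|)^{1/2}.
\]
The product of these two factors is $O(e^{2\ep T}\mathfrak n)$, and there are at most $n$ points of each kind. Including the factor $e^{\ep NT}$, we obtain
\[
\E\|B\|_{HS}^2=O\big(T^{2n}e^{2T}e^{4\ep nT}\mathfrak n^n\big).
\]
Substituting this into \eqref{eq:recursion} proves the theorem.
\end{proof}

\end{document}
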